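\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand\R{\mathbb R}
\newcommand\W{\mathbf W}
\DeclareMathOperator{\capp}{cap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[The Wiener criterion for quasiminimizers]{Admissible weights, Harnack inequalities and the Wiener criterion for quasiminimizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the boundary points that are regular for quasiminimizers of the $p$-energy in $\R^n$, $1<p<n$. They are the points at which the Wiener series diverges with every exponent. For each $Q>1$, both the Wiener criterion and the Kellogg property fail for $Q$-quasiminimizers. The proof rests on the $p$-admissibility of all negative powers of $p$-superharmonic functions, which we obtain by passing back and forth between Poincar\'e and Harnack inequalities.
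\end{abstract}

\maketitle

\section{Introduction}

A classical problem in potential theory is to identify the boundary points at which solutions of a Dirichlet problem attain their boundary values. For the $p$-Laplace equation they are described by the Wiener criterion, whose sufficiency is due to Maz'ya \cite{Maz} and whose necessity is due to Kilpel\"ainen and Mal\'y \cite{KM}. The same criterion applies to all divergence form equations of $p$-Laplace type, see \cite{LSW,KM}.

In this work, we show that it does not apply to quasiminimizers, and we find the criterion that does. Throughout, $1<p<n$ and $\Omega\subset\R^n$ is bounded and open. A function $u\in W^{1,p}_{\rm loc}(\Omega)$ is a \emph{$Q$-quasiminimizer} if
\begin{equation}\label{eq:qm}
\int_{\{\varphi\ne0\}}|\nabla u|^p\,dx\le Q\int_{\{\varphi\ne0\}}|\nabla(u+\varphi)|^p\,dx
\end{equation}
for every $\varphi\in W^{1,p}(\Omega)$ with compact support in $\Omega$. We always take the continuous representative of $u$. A point $x_0\in\partial\Omega$ is \emph{$Q$-regular} if $u(x)\to f(x_0)$ as $x\to x_0$ whenever $f\in C(\overline\Omega)\cap W^{1,p}(\Omega)$ and $u$ is a $Q$-quasiminimizer with $u-f\in W^{1,p}_0(\Omega)$. Let
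\[
\gamma_j=\biggl(\frac{\capp_p(\overline B(x_0,2^{-j})\setminus\Omega)}{2^{-j(n-p)}}\biggr)^{\frac1{p-1}},\qquad j=0,1,2,\dots.
\]
The Wiener criterion states that $x_0$ is $1$-regular if and only if $\sum_j\gamma_j=\infty$.

Quasiminimizers were introduced by Giaquinta and Giusti \cite{GG}. They satisfy the Harnack inequality \cite{DT,KS} and have a rich potential theory \cite{KiM}, although there is no equation and no comparison principle. Ziemer \cite{Z} gave a sufficient condition for boundary regularity. The best known one is due to J.~Bj\"orn \cite{JB} and to DiBenedetto and Gianazza \cite{DG}: for every $Q$ there is an exponent $a=a(n,p,Q)\ge1$ such that
\begin{equation}\label{eq:suff}
\sum_j\gamma_j^a=\infty\quad\Longrightarrow\quad x_0\text{ is $Q$-regular}.
\end{equation}
To our knowledge two questions have remained open. The first is whether one may take $a=1$, so that quasiminimizers and $p$-harmonic functions have the same regular points. The second is whether the Kellogg property holds, that is, whether the points that are not $Q$-regular form a set of capacity zero. A.~Bj\"orn \cite{AB} proved a weak Kellogg property, in which the exceptional set may depend on the quasiminimizer. Our main result gives a converse to \eqref{eq:suff}.

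\begin{theorem}\label{thm:main}
Let $1<p<n$ and $x_0\in\partial\Omega$. Then the following conditions are equivalent:
\begin{itemize}
\item[(1)] $x_0$ is $Q$-regular for every $Q\ge1$.
\item[(2)] $\sum_j\gamma_j^a=\infty$ for every $a\ge1$.
\end{itemize}
Moreover, for every $a>1$ there is $Q_a$, depending only on $n$, $p$ and $a$, such that $x_0$ is not $Q_a$-regular if $\sum_j\gamma_j^a<\infty$. These constants satisfy $Q_a\to1$ as $a\to1$.
\end{theorem}

Both questions then have a negative answer, even for $Q$ arbitrarily close to one.

\begin{corollary}\label{cor:main}
Let $1<p<n$.
\begin{itemize}
\item[(1)] There are a bounded open set $\Omega$ and a compact set $E\subset\partial\Omega$ of positive capacity such that quasievery point of $E$ is $1$-regular, but no point of $E$ is $Q$-regular for any $Q>1$.
\item[(2)] For every $Q\ge1$ there are $Q'>Q$ and a bounded open set with a boundary point that is $Q$-regular but not $Q'$-regular.
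\end{itemize}
\end{corollary}

The irregular quasiminimizers come from weighted $p$-Laplace equations whose weights are very small on the complement of $\Omega$. To solve these equations with pointwise control, we need a Poincar\'e inequality for the weights.

\begin{theorem}\label{thm:weights}
Let $G$ be a positive $p$-superharmonic function in $\R^n$ and let $\theta>0$. Then $G^{-\theta}$ is a $p$-admissible weight, with constants depending only on $n$, $p$ and $\theta$.
\end{theorem}

For small $\theta$ this follows from the theory of Muckenhoupt weights. For large $\theta$ the weight need not belong to $A_p$, as the fundamental solution shows. Our proof, in Section \ref{sec:weights}, uses an idea of Elenius and Kinnunen \cite[Section 7]{EK}. They compare a function with its $p$-harmonic replacement and show that doubling, a Poincar\'e inequality for zero boundary values and the elliptic Harnack inequality together imply the full Poincar\'e inequality. See \cite{HS} for the linear case and \cite{Y} for related results on $p$-energies. We apply their argument repeatedly. Solutions for the weight $G^{-\theta-\varepsilon}$ are quasiminimizers for the weight $G^{-\theta}$. Hence a Poincar\'e inequality for $G^{-\theta}$ gives a Harnack inequality, and then a Poincar\'e inequality, for $G^{-\theta-\varepsilon}$. The step $\varepsilon$ depends only on $p$, so every exponent is reached.

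In Section \ref{sec:quasi} we give conditions under which a weighted supersolution is an unweighted quasisuperminimizer. The model is a power of the fundamental solution. Such power-type quasiminimizers were studied in \cite{BBp} and used in \cite{JB} to examine the sharpness of the exponent in \eqref{eq:suff}. In Section \ref{sec:irregular} we build a supersolution that behaves like the $a$th power of a capacitary potential in every annulus around $x_0$, and we prove Theorem \ref{thm:main}. Section \ref{sec:examples} contains the examples for Corollary \ref{cor:main}.

We do not determine the critical exponent for a fixed $Q$. We also do not treat $p=n$, where Hardy's inequality fails. For $p>n$ all boundary points are regular.

\section{Preliminaries}

We write $A\approx B$ if $C^{-1}A\le B\le CA$, and we set $\kappa=\frac{n-p}{p-1}$. Hardy's inequality states that
\begin{equation}\label{eq:hardy}
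\bigl\|\varphi/|x|\bigr\|_p\le \tfrac{p}{n-p}\|\nabla\varphi\|_p,\qquad\varphi\in W^{1,p}(\R^n).
\end{equation}

\subsection{Weights and quasiminimizers}
A weight $w$ on an open set $O$ is \emph{tame} if $w$ and $1/w$ are locally bounded in $O$. We write $w(A)=\int_Aw\,dx$ and $\|g\|_{p,w}=(\int|g|^pw\,dx)^{1/p}$. A \emph{test function} is a bounded function in $W^{1,p}(O)$ with compact support in $O$. For a tame weight, $u\in W^{1,p}_{\rm loc}(O)$ is a \emph{$w$-supersolution} if
\[
\int|\nabla u|^{p-2}\nabla u\cdot\nabla\varphi\,w\,dx\ge0
\]
for all test functions $\varphi\ge0$. It is \emph{$w$-harmonic} if equality holds for all test functions. The left-hand side equals $\int\varphi\,d\sigma$ for a measure $\sigma$, the Riesz measure of $u$. We use the lower semicontinuous regularization of a supersolution, which is quasicontinuous. Being a supersolution is a local property, and the minimum of two supersolutions is a supersolution, see \cite{HKM}.

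We call $u$ a \emph{$Q$-quasiminimizer for $w$} if \eqref{eq:qm} holds with $w\,dx$ in place of $dx$, and a \emph{$Q$-quasisuperminimizer for $w$} if this holds for $\varphi\ge0$. By truncation it suffices to consider bounded $\varphi$. We omit $w$ when $w=1$.

A weight on $\R^n$ is \emph{$p$-admissible} if $w(2B)\le Cw(B)$ and
\[
\inf_{m\in\R}\int_B|f-m|^pw\,dx\le Cr^p\int_{4B}|\nabla f|^pw\,dx
\]
for all balls $B$ of radius $r$ and all Lipschitz functions $f$. This is equivalent to the definition in \cite{HKM}, see \cite[Chapter 20]{HKM} and \cite[Appendix A]{BB}. A weight comparable to a $p$-admissible one is $p$-admissible.

The following Harnack inequality is from \cite{KS}, combined with \cite{KZ}.

\begin{theorem}\label{thm:harnack}
Let $w$ be tame and $p$-admissible. A nonnegative $Q$-quasiminimizer $u$ for $w$ in a ball $4B$ has a continuous representative, and $\sup_Bu\le C\inf_Bu$. The constant depends only on $p$, $Q$ and the admissibility constants.
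\end{theorem}

\subsection{Capacity and Wolff potentials}
For a measure $\sigma$, let
\begin{align*}
\W^\sigma(x;t_1,t_2)&=\int_{t_1}^{t_2}\Bigl(\frac{\sigma(B(x,t))}{t^{n-p}}\Bigr)^{\frac1{p-1}}\frac{dt}t,\\
\W_w^\sigma(x,R)&=\int_0^R\Bigl(\frac{t^p\sigma(B(x,t))}{w(B(x,t))}\Bigr)^{\frac1{p-1}}\frac{dt}t .
\end{align*}
The next estimate is from \cite{KM} for $w=1$, and from \cite{Mi} in general. See also \cite[Chapter 21]{HKM}.

\begin{theorem}\label{thm:wolff}
Let $w$ be tame and $p$-admissible, and let $V$ be a nonnegative $w$-supersolution in $B(x,3R)$ with Riesz measure $\sigma$. Then
\[
C^{-1}\W^\sigma_w(x,R)\le V(x)\le C\Bigl(\inf_{B(x,R)}V+\W^\sigma_w(x,2R)\Bigr),
\]
where $C$ depends only on $n$, $p$ and the admissibility constants.
\end{theorem}

We say that $\sigma$ has \emph{finite energy} if it has compact support and $\int|\varphi|\,d\sigma\le C\|\nabla\varphi\|_p$ for all $\varphi\in C_0^\infty(\R^n)$.

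\begin{lemma}\label{lem:pot}
Assume that $\sigma$ has finite energy.
\begin{itemize}
\item[(1)] There is a nonnegative supersolution $U_\sigma$ in $\R^n$ with Riesz measure $\sigma$ such that
\[
U_\sigma(x)\approx\W^\sigma(x;0,\infty)\quad\text{and}\quad\inf_{B(x,t)}U_\sigma\approx\W^\sigma(x;t,\infty).
\]
\item[(2)] Let $w$ be tame and $p$-admissible, and let $\sigma$ be supported in $\overline B(0,R)$. There is a nonnegative $w$-supersolution $V$ in $B(0,R)$ with $V(x)\approx\W_w^\sigma(x,4R)$.
\end{itemize}
The constants depend only on $n$, $p$ and, in (2), the admissibility constants.
\end{lemma}

\begin{proof}
(1) Let $U_\sigma$ minimize $\frac1p\|\nabla u\|_p^p-\int u\,d\sigma$ in the homogeneous Sobolev space. It is nonnegative and belongs to $L^{np/(n-p)}$, so its infimum is zero. The first estimate follows by letting $R\to\infty$ in Theorem \ref{thm:wolff}.

For $y\in B(x,t)$ we have $\W^\sigma(y;t,\infty)\approx\W^\sigma(x;t,\infty)$. Moreover, $\W^\sigma(y;0,t)^{p-1}$ is at most $Ct^p$ times the maximal function of $\sigma|_{B(x,2t)}$ at $y$. By the weak type estimate, on half of $B(x,t)$ this is at most
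\[
Ct^{p-n}\sigma(B(x,2t))\le C\,\W^\sigma(x;t,\infty)^{p-1}.
\]
This proves the second estimate.

(2) Let $D=B(0,20R)$ and let $V\in W^{1,p}_0(D)$ be the $w$-supersolution with Riesz measure $\sigma$. For $x\in B(0,R)$ put $m=\inf_{B(x,4R)}V$. Testing with $\min\{V,m\}$ and using the weighted Poincar\'e inequality for zero boundary values, we obtain
\[
m^pw(B(x,4R))\le CR^p\|\nabla\min\{V,m\}\|_{p,w}^p\le CR^pm\,\sigma(D).
\]
Since $\sigma(B(x,t))=\sigma(D)$ for $t>2R$, both $m$ and $\W_w^\sigma(x,8R)$ are at most $C\,\W_w^\sigma(x,4R)$. Now apply Theorem \ref{thm:wolff} with radius $4R$.
\end{proof}

For a compact set $F$, the capacity $\capp_p(F)$ is the infimum of $\|\nabla\varphi\|_p^p$ over $\varphi\in C_0^\infty(\R^n)$ with $\varphi\ge1$ on $F$. The capacitary measure $\sigma$ of $F$ is supported in $F$, has finite energy and has total mass $\capp_p(F)$. Its potential satisfies $U_\sigma\le1$, with equality quasieverywhere in $F$.

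\section{Weighted equations and quasiminimizers}\label{sec:quasi}

We begin with a standard form of the logarithmic Caccioppoli inequality. What matters for us is that the constant stays bounded as $\theta$ grows.

\begin{lemma}\label{lem:log}
Let $G$ be a supersolution in $\R^n$ which is also a tame weight, and let $\theta\ge0$. Then every test function $\varphi$ satisfies
\[
\|\varphi\nabla\log G\|_{p,G^{-\theta}}\le\frac p{p-1+\theta}\|\nabla\varphi\|_{p,G^{-\theta}}.
\]
\end{lemma}

\begin{proof}
Testing with $|\varphi|^pG^{1-p-\theta}$ gives
\[
(p-1+\theta)\int|\varphi\nabla\log G|^pG^{-\theta}\,dx\le p\int|\varphi\nabla\log G|^{p-1}|\nabla\varphi|G^{-\theta}\,dx.
\]
The claim follows from H\"older's inequality.
\end{proof}

A small change of weight acts as a lower order term. That such terms lead to quasiminimizers goes back to \cite{GG}.

\begin{lemma}\label{lem:drift}
Let $w_0$ and $w_1=e^hw_0$ be tame weights in $O$, where $h\in W^{1,p}_{\rm loc}(O)$. Assume that $0<\varepsilon<1$ and
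\[
\|\varphi\nabla h\|_{p,w_0}\le\varepsilon\|\nabla\varphi\|_{p,w_0}
\]
for all test functions. Let $Q=(\frac{1+\varepsilon}{1-\varepsilon})^p$. Then $w_1$-harmonic functions are $Q$-quasiminimizers for $w_0$, and $w_1$-supersolutions are $Q$-quasisuperminimizers for $w_0$.
\end{lemma}

\begin{proof}
Let $\varphi$ be a test function, nonnegative in the second case, and let $v=u+\varphi$. Let $X$ and $Y$ be the norms of $\nabla u$ and $\nabla v$ in $L^p(\{\varphi\ne0\},w_0\,dx)$. Testing with $\varphi e^{-h}$ gives
\[
X^p\le\int_{\{\varphi\ne0\}}|\nabla u|^{p-2}\nabla u\cdot(\nabla v-\varphi\nabla h)\,w_0\,dx\le X^{p-1}\bigl(Y+\varepsilon(X+Y)\bigr).
\]
Thus $(1-\varepsilon)X\le(1+\varepsilon)Y$.
\end{proof}

The next lemma allows large changes of weight, provided that the weight is comparable to a power of the supersolution measured from a slowly varying level.

\begin{lemma}\label{lem:power}
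Let $0<s<p-1$ and $M\ge1$. There are $\varepsilon>0$, $Q$ and $C$, depending only on $n$, $p$, $s$ and $M$, with the following property. Let $w$ be a tame weight and $\psi$ a $w$-supersolution in $O=\R^n\setminus\{0\}$. Let $b$ be locally Lipschitz in $O$. Assume that $\rho=\psi-b$ is positive and
\[
M^{-1}\le w\rho^s\le M,\qquad|\nabla b|\le\varepsilon\rho/|x| .
\]
Then $\psi$ is a $Q$-quasisuperminimizer in $O$, and all test functions $\varphi\ge0$ satisfy
\begin{equation}\label{eq:psihardy}
\|\varphi\rho^{-1}\nabla\psi\|_p\le C\|\nabla\varphi\|_p.
\end{equation}
\end{lemma}

\begin{proof}
Note that $\rho$ and $1/\rho$ are locally bounded. We take $\varepsilon\le1$ and write $y=\varphi/\rho$. Testing with $\varphi^p\rho^{1-p+s}$ gives
\[
(p-1-s)\int|y\nabla\psi|^pw\rho^s\,dx\le p\int|y\nabla\psi|^{p-1}\bigl(|\nabla\varphi|+y|\nabla b|\bigr)w\rho^s\,dx.
\]
Since $y|\nabla b|\le\varphi/|x|$, H\"older's inequality and \eqref{eq:hardy} give \eqref{eq:psihardy}.

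Let $v=\psi+\varphi$, and let $X$ and $Y$ be the norms of $\nabla\psi$ and $\nabla v$ in $L^p(\{\varphi>0\})$. We test with $(\rho+\varphi)^{1+s}-\rho^{1+s}$, whose gradient is
\[
(1+s)\rho^s\Bigl((1+y)^s\nabla v-\nabla\psi-\bigl((1+y)^s-1\bigr)\nabla b\Bigr).
\]
We have $(1+y)^s\le(1+y)^{p-1}$ and $(1+y)^s-1\le sy(1+y)^{p-1}$. Therefore
\begin{align*}
X^p&\le C\int_{\{\varphi>0\}}\bigl((1+y)|\nabla\psi|\bigr)^{p-1}\Bigl(|\nabla v|+\varepsilon\frac\varphi{|x|}\Bigr)dx\\
&\le C(X+Y)^{p-1}\bigl(Y+\varepsilon(X+Y)\bigr).
\end{align*}
In the last step we used \eqref{eq:psihardy}, \eqref{eq:hardy} and $\|\nabla\varphi\|_p\le X+Y$. If $Y<\varepsilon X$, this gives $X^p\le C\varepsilon X^p$, which is impossible for small $\varepsilon$. Hence $X\le Y/\varepsilon$.
\end{proof}

Finally, an obstacle problem places a quasiminimizer below a quasisuperminimizer. The argument resembles the proof of the minimum property in \cite{KiM}.

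\begin{lemma}\label{lem:obstacle}
Let $\psi\in W^{1,p}(\Omega)$ be a $Q$-quasisuperminimizer, and let $f\in W^{1,p}(\Omega)$ satisfy $(f-\psi)_+\in W^{1,p}_0(\Omega)$. Then there is a $Q$-quasiminimizer $u$ with $u-f\in W^{1,p}_0(\Omega)$ and $u\le\psi$ almost everywhere.
\end{lemma}

\begin{proof}
Let $u$ minimize the $p$-energy over $\{v\in f+W^{1,p}_0(\Omega):v\le\psi\}$. This closed convex set contains $\min\{f,\psi\}$. If $\varphi\le0$, then $u+\varphi$ is a competitor, so \eqref{eq:qm} holds with constant one.

Let $\varphi\ge0$ and $v=u+\varphi$. Then $\min\{v,\psi\}$ is a competitor which equals $u$ on $\{\varphi=0\}$, and $0\le(v-\psi)_+\le\varphi$. Applying the assumption on $\psi$ to $(v-\psi)_+$, we obtain
\[
\int_{\{\varphi>0\}}|\nabla u|^p\,dx\le\int_{\{\varphi>0,\,v\le\psi\}}|\nabla v|^p\,dx+\int_{\{v>\psi\}}|\nabla\psi|^p\,dx\le Q\int_{\{\varphi>0\}}|\nabla v|^p\,dx.
\]
For general $\varphi$, add the inequalities for its positive and negative parts.
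\end{proof}

\section{Harnack implies admissibility}\label{sec:weights}

The following proposition is the weighted Euclidean case of the result of Elenius and Kinnunen \cite[Section 7]{EK}. We include their argument in a shortened form.

\begin{proposition}\label{prop:EK}
Let $w$ be a tame doubling weight on $\R^n$. Assume that for every ball $B$, with radius $r$,
\begin{itemize}
\item[(1)] $\|\varphi\|_{p,w}\le Cr\|\nabla\varphi\|_{p,w}$ for all $\varphi\in W^{1,p}_0(B)$, and
\item[(2)] $\sup_Bu\le C\inf_Bu$ for all nonnegative $w$-harmonic functions $u$ in $4B$.
\end{itemize}
Then $w$ is $p$-admissible, with constants depending only on $p$ and the constants in the assumptions.
\end{proposition}

\begin{proof}
Write $[g]_A=(w(A)^{-1}\int_A|g|^pw\,dx)^{1/p}$ and $N(g)=r[\nabla g]_{4B}$. Let $0<\varepsilon<1$. Constants denoted by $C$ do not depend on $\varepsilon$.

For a Lipschitz function $g\ge0$, let $u_g\ge0$ be the $w$-harmonic function with $u_g-g\in W^{1,p}_0(4B)$. By (1) and the minimizing property, $[g-u_g]_{4B}\le CN(g)$. By (2) and doubling,
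\begin{equation}\label{eq:localize}
[g]_B\le C\inf_Bu_g+CN(g)\le C[g]_{\varepsilon B}+C_\varepsilon N(g).
\end{equation}

Let $f\ge0$ be Lipschitz and assume that $w(B\cap\{f=0\})\ge w(B)/2$. Put $k=\inf_{\varepsilon B}u_f$ and $g=|f-k|$, so that $N(g)=N(f)$. The usual iteration of (2) gives $\alpha>0$ such that
\[
\osc_{\varepsilon B}u_f\le C\varepsilon^\alpha\sup_Bu_f\le C\varepsilon^\alpha k.
\]
Hence $[g]_{\varepsilon B}\le C\varepsilon^\alpha k+C_\varepsilon N(f)$. Since $g=k$ on half of $B$, \eqref{eq:localize} implies
\[
2^{-1/p}k\le[g]_B\le C\varepsilon^\alpha k+C_\varepsilon N(f).
\]
We fix $\varepsilon$ small and absorb the first term on the right. This gives $[f]_B\le k+[g]_B\le CN(f)$. For a general Lipschitz function $f$, apply this to $(f-m)_+$ and $(m-f)_+$, where $m$ is a median of $f$ in $B$ with respect to $w\,dx$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weights}]
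Replacing $G$ by $\min\{G,k\}$ and letting $k\to\infty$ at the end, we may assume that $G$ is a bounded supersolution. Then $w_t=G^{-t}$ is tame for $0\le t\le\theta$.

The weak Harnack inequality \cite[Chapter 3]{HKM} shows that $\inf_BG\le C\inf_{2B}G$, and that $G\le C\inf_BG$ on half of $B$, for every ball $B$. Consequently,
\begin{equation}\label{eq:volume}
w_t(B)\approx|B|\bigl(\inf_BG\bigr)^{-t},
\end{equation}
and $w_t$ is doubling. If $B$ has radius $r$ and $\varphi\in C_0^\infty(B)$, then Lemma \ref{lem:log} gives
\[
\|\varphi\|_{p,w_t}\le2r\|\nabla(\varphi G^{-t/p})\|_p\le2r\Bigl(1+\frac t{p-1+t}\Bigr)\|\nabla\varphi\|_{p,w_t}.
\]
Thus every $w_t$ satisfies assumption (1) of Proposition \ref{prop:EK}.

Choose an integer $m$ with $\varepsilon=\theta/m\le\frac{p-1}{2p}$. The weight $w_0=1$ is $p$-admissible. Assume that $w_t$ is $p$-admissible and $t+\varepsilon\le\theta$. By Lemma \ref{lem:log}, the function $h=-\varepsilon\log G$ satisfies
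\[
\|\varphi\nabla h\|_{p,w_t}\le\tfrac12\|\nabla\varphi\|_{p,w_t}.
\]
By Lemma \ref{lem:drift}, $w_{t+\varepsilon}$-harmonic functions are $3^p$-quasiminimizers for $w_t$. They satisfy the Harnack inequality by Theorem \ref{thm:harnack}. Proposition \ref{prop:EK} now shows that $w_{t+\varepsilon}$ is $p$-admissible. We reach $w_\theta$ after $m$ steps, with constants depending only on $n$, $p$ and $\theta$.
\end{proof}

\section{A convergent series implies irregularity}\label{sec:irregular}

In this section $x_0=0$, $a>1$ and $\Gamma=\sum_j\gamma_j^a<\infty$. We may assume that $\sum_j\gamma_j=\infty$, since otherwise $0$ is not even $1$-regular. We set
\[
\theta=(a-1)(p-1).
\]
We will choose parameters $K$, $L$ and $0<\delta\le\min\{1,\kappa/2\}$, in this order, depending only on $n$, $p$ and $a$. Constants denoted by $c$ and $C$, or implicit in $\approx$, depend only on $n$, $p$ and $a$, and never on $\delta$. A dilation of $\Omega$ by a power of two shifts the sequence $(\gamma_j)$. We may therefore assume that $\Gamma$ is as small as we wish, after $\delta$ has been fixed.

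\subsection{The weight}
We first replace $(\gamma_j)$ by a slowly varying majorant. For $r>0$, let
\[
\eta(r)=\sum_{i\ge0}\gamma_i\min\{2^ir,(2^ir)^{-1}\}^\delta .
\]
This function is positive, bounded and locally Lipschitz, and
\begin{equation}\label{eq:eta}
r|\eta'(r)|\le\delta\eta(r),\qquad\gamma_i\le\eta(2^{-i}),\qquad\int_0^\infty\eta(r)^a\frac{dr}r\le C_\delta\Gamma.
\end{equation}
The last bound follows from H\"older's inequality.

For $i\ge0$, let $\mu_i$ be the capacitary measure of
\[
E_i=\{x:2^{-i-1}\le|x|\le2^{-i}\}\setminus\Omega,
\]
and let $\mu=\sum_i\mu_i$. The mass of $\mu_i$ is at most $\gamma_i^{p-1}2^{-i(n-p)}$. By \eqref{eq:eta} and $\delta\le\kappa/2$, summing a geometric series gives
\begin{equation}\label{eq:mass}
\mu(B(0,r))\le C\eta(r)^{p-1}r^{n-p},\qquad r>0.
\end{equation}
For $x\ne0$, we define
\[
\tau(x)=\frac{\eta(|x|)}\delta,\qquad P(x)=\W^\mu(x;0,|x|/4),\qquad Z=\tau+P,\qquad S=PZ^{a-1}.
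\]
The ball $B(x,|x|/4)$ meets at most three of the sets $E_i$, and $U_{\mu_i}\le1$. Thus $P\le C$ by Lemma \ref{lem:pot}. At quasievery $x\in E_i$ we have
\[
1=U_{\mu_i}(x)\le C\,\W^{\mu_i}(x;0,\infty)\le CP(x)+C\gamma_i.
\]
Since $\Gamma$ is small, it follows that
\begin{equation}\label{eq:Plarge}
S\ge P^a\ge c\quad\text{quasieverywhere in }B(0,1)\setminus\Omega .
\end{equation}

\begin{lemma}\label{lem:w}
There is a tame weight $w$ on $\R^n\setminus\{0\}$ such that $w\approx Z^{-\theta}$, $\log w\in W^{1,p}_{\rm loc}(\R^n\setminus\{0\})$ and
\[
\|\varphi\nabla\log w\|_p\le C_0\theta\|\nabla\varphi\|_p
\]
for all test functions in $\R^n\setminus\{0\}$. The constant $C_0$ depends only on $n$ and $p$.
\end{lemma}

\begin{proof}
Let $\chi_i$, $i\in\mathbb Z$, be a smooth partition of unity with $|\nabla\chi_i|\le C2^i$ and $\chi_i$ supported in $\{2^{-i-1}<|x|<2^{-i+1}\}$. Let $\sigma_i$ be the restriction of $\mu$ to $\{2^{-i-2}<|x|<2^{-i+2}\}$, and let
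\[
H_i=\delta^{-1}\eta(2^{-i})+U_{\sigma_i}.
\]
This is a bounded supersolution in $\R^n$. By Lemma \ref{lem:pot}, \eqref{eq:eta} and \eqref{eq:mass}, we have $H_i\approx Z$ on the support of $\chi_i$, with constants depending only on $n$ and $p$.

Define $\log w=-\theta\sum_i\chi_i\log H_i$. Then $w\approx Z^{-\theta}$. Since $\sum_i\nabla\chi_i=0$,
\[
\frac{|\nabla\log w|}\theta\le\sum_i\chi_i|\nabla\log H_i|+\sum_i|\nabla\chi_i|\Bigl|\log\frac{H_i}Z\Bigr|\le\sum_i\chi_i|\nabla\log H_i|+\frac C{|x|}.
\]
Lemma \ref{lem:log} gives $\|\chi_i\varphi\nabla\log H_i\|_p\le\frac p{p-1}\|\nabla(\chi_i\varphi)\|_p$. We sum the $p$th powers, using the bounded overlap of the supports, and apply \eqref{eq:hardy}.
\end{proof}

\subsection{Supersolutions in annuli}
Let $K\ge1$ and $L\ge4$. For $j\in\mathbb Z$, we set
\[
r_j=L^{-2j},\qquad T_j=\{L^{-3}r_j<|x|<r_j\},\qquad\tau_j=\frac{\eta(r_j)}\delta,\qquad\beta_j=\delta\tau_j^a.
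\]
Let $k_j=1$ in $\{2L^{-3}r_j\le|x|\le r_j/2\}$ and $k_j=K$ elsewhere. Denote by $k_j^-(x)$ and $k_j^+(x)$ the infimum and the supremum of $k_j$ over $B(x,|x|/4)$.

Theorem \ref{thm:weights} enters through the next lemma.

\begin{lemma}\label{lem:V}
There is $C_1\ge1$, depending only on $n$, $p$ and $a$, with the following property. If $\delta$ is small enough, depending on $L$, then there are $w$-supersolutions $V_j$ in $T_j$ such that
\begin{equation}\label{eq:V}
\frac1{C_1}\Bigl(k_j^-S+K\beta_j\frac{r_j^\kappa}{|x|^\kappa}\Bigr)\le V_j\le C_1\Bigl(k_j^+S+K\beta_j\frac{r_j^\kappa}{|x|^\kappa}\Bigr)\quad\text{in }T_j.
\end{equation}
Moreover, $Z\le C\tau_j$ on a subset of $T_j$ of positive measure.
\end{lemma}

\begin{proof}
In this proof the constants do not depend on $K$ or $L$. Let $r=r_j$, and let $\sigma$ be the restriction of $\mu$ to $\{L^{-3}r/2<|x|<2r\}$. Put\[
G=\tau_j+U_\sigma,\qquad z(x,t)=\tau_j+\W^\sigma(x;t,\infty).
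\]
For $x\in T_j$, the measures $\sigma$ and $\mu$ agree in $B(x,|x|/4)$. By \eqref{eq:mass},
\[
\W^\sigma(x;|x|/4,\infty)\le CL^{3\kappa}\eta(r)\le\tau_j
\]
if $\delta$ is small. We also require $L^{3\delta}\le2$, so that $\tau\approx\tau_j$ in $T_j$. For $x\in T_j$ we then have
\begin{equation}\label{eq:z}
z(x,t)\approx\tau_j\quad\text{for }t\ge|x|/4,\qquad z(x,0)=z(x,|x|/4)+P(x)\approx Z(x).
\end{equation}
In particular $G\approx Z$ in $T_j$. If $|x|=r/2$, then the infimum of $G$ over $B(x,|x|/4)\subset T_j$ is at most $C\tau_j$, by Lemma \ref{lem:pot}. This proves the last claim.

Let $\tilde w=w$ in $T_j$ and $\tilde w=G^{-\theta}$ elsewhere. Then $\tilde w\approx G^{-\theta}$ is tame in $\R^n$, and it is $p$-admissible by Theorem \ref{thm:weights}. By \eqref{eq:volume} and Lemma \ref{lem:pot},
\[
\tilde w(B(x,t))\approx t^nz(x,t)^{-\theta}.
\]
Let $\sigma_0$ be the multiple of Lebesgue measure on $B(0,L^{-3}r/4)$ with total mass $m=(K\eta(r))^{p-1}r^{n-p}$, and let $\nu=k_j^{p-1}\sigma+\sigma_0$. Then $\nu$ has finite energy, and its total mass is comparable to $m$ by \eqref{eq:mass}. Lemma \ref{lem:pot} gives a $\tilde w$-supersolution $V_j$ in $B(0,2r)$ with
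\[
V_j(x)\approx\int_0^{8r}\Bigl(\frac{\nu(B(x,t))}{t^{n-p}}\Bigr)^{\frac1{p-1}}z(x,t)^{a-1}\,\frac{dt}t .
\]

Let $x\in T_j$. For $t\ge2|x|$ the ball $B(x,t)$ contains the support of $\sigma_0$. By \eqref{eq:z}, the integral over $|x|/4<t<8r$ is therefore comparable to
\[
K\eta(r)\tau_j^{a-1}(r/|x|)^\kappa=K\beta_j(r/|x|)^\kappa.
\]
For $t<|x|/4$ the ball $B(x,t)$ does not meet the support of $\sigma_0$. The integral over this range lies between $k_j^-(x)I$ and $k_j^+(x)I$, where
\[
I=-\int_0^{|x|/4}z(x,t)^{a-1}\,\partial_tz(x,t)\,dt=\frac{z(x,0)^a-z(x,|x|/4)^a}a.
\]
By \eqref{eq:z}, $I\approx P(x)Z(x)^{a-1}=S(x)$. This proves \eqref{eq:V}.
\end{proof}

\subsection{Pasting}
The factor $k_j$ makes $V_j$ large near both boundary spheres of $T_j$. This allows us to paste the functions together, after adding constants.

\begin{proposition}\label{prop:psi}
There is a nonnegative $\psi\in W^{1,p}_{\rm loc}(\R^n)$ with the following properties.
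\begin{itemize}
\item[(1)] It is a $Q_a$-quasisuperminimizer in $\R^n\setminus\{0\}$, where $Q_a$ depends only on $n$, $p$ and $a$, and $Q_a\to1$ as $a\to1$.
\item[(2)] It is quasicontinuous, and there is $\lambda>0$ such that $\psi\ge\lambda$ quasieverywhere in $B(0,1)\setminus\Omega$.
\item[(3)] The set $\{\psi<\lambda/2\}$ has positive measure in every ball centered at $0$.
\end{itemize}
\end{proposition}

\begin{proof}
Choose $K=C_1^2$, and set
\[
b_j=L^{5\kappa/2}\sum_{i<j}\beta_i,\qquad\psi_j=b_j+V_j.
\]
The series converges by \eqref{eq:eta}. We also have $2^{-a}\le\beta_{j+1}/\beta_j\le2^a$. The annuli $T_j$ cover $\R^n\setminus\{0\}$. Only consecutive ones intersect, and
\[
T_j\cap T_{j+1}=\{L^{-1}r_{j+1}<|x|<r_{j+1}\}.
\]

In the collar $\{\frac34r_{j+1}<|x|<r_{j+1}\}$ we have $k_j^+=1$ and $k_{j+1}^-=K$. Thus \eqref{eq:V} gives $V_{j+1}\ge C_1S$ and
\[
\psi_{j+1}-\psi_j\ge\beta_j\bigl(L^{5\kappa/2}-C_1K2^\kappa L^{2\kappa}\bigr).
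\]
In the collar $\{L^{-1}r_{j+1}<|x|<\frac43L^{-1}r_{j+1}\}$ we have $k_j^-=K$ and $k_{j+1}^+=1$. The terms containing $S$ cancel again, and
\[
\psi_j-\psi_{j+1}\ge\beta_j\bigl(C_12^{-\kappa}L^{3\kappa}-L^{5\kappa/2}-C_1K2^aL^\kappa\bigr).
\]
We fix $L$ so large that both right-hand sides are nonnegative, and define
\[
\psi(x)=\min\{\psi_j(x):x\in T_j\}.
\]
By the two collar inequalities, every $x\ne0$ has a neighborhood in which $\psi$ is one of the $\psi_j$ or the minimum of two of them. Hence $\psi$ is a quasicontinuous $w$-supersolution in $\R^n\setminus\{0\}$.

From now on, constants may depend on $K$ and $L$. Let $\tilde b$ be the radial function which equals $b_j$ on $\{|x|=r_j\}$ and is affine in $\log|x|$ in between. In $T_j$ we have $\beta_j\approx\delta\tau^a$, and $|\tilde b-b_j|+|x||\nabla\tilde b|\le C\beta_j$. Thus \eqref{eq:V} implies
\begin{equation}\label{eq:psi}
cS-C\delta\tau^a\le\psi-\tilde b\le CS+C\delta\tau^a .
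\end{equation}
Put $b=\tilde b-\tau^a$ and $\rho=\psi-b$. If $\delta$ is small, then \eqref{eq:psi} and \eqref{eq:eta} give
\[
\rho\approx\tau^a+S\approx Z^a\quad\text{and}\quad|x||\nabla b|\le C\delta\tau^a\le C\delta\rho.
\]
Hence $w\rho^s\approx1$, where $s=\theta/a<p-1$. None of these constants depends on $\delta$, so we can fix $\delta$ so small that Lemma \ref{lem:power} applies. It shows that $\psi$ is a quasisuperminimizer, with a constant depending only on $n$, $p$ and $a$. If $C_0\theta<1$, then Lemmas \ref{lem:drift} and \ref{lem:w} also give the constant $(\frac{1+C_0\theta}{1-C_0\theta})^p$. Since $\theta\to0$ as $a\to1$, this proves (1).

The functions $\psi$ and $\rho$ are bounded, because $P$, $\tau$ and $\tilde b$ are bounded. Applying \eqref{eq:psihardy} to cutoff functions, we see that the integral of $|\nabla\psi|^p$ over $\{2^{-i-1}<|x|<2^{-i}\}$ is at most a constant times $2^{-i(n-p)}$. Thus $\nabla\psi$ is in $L^p$ near the origin. A point has zero capacity, so $\psi\in W^{1,p}_{\rm loc}(\R^n)$.

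By \eqref{eq:V} we have $\psi\ge S/C_1$. Hence (2) follows from \eqref{eq:Plarge}, with $\lambda$ depending only on $n$, $p$ and $a$. Finally, \eqref{eq:psi} and the last claim of Lemma \ref{lem:V} show that
\[
\psi\le\sup_ib_i+C\tau_j^a\le C_\delta\Gamma
\]
on a subset of positive measure of every $T_j$. In the last step we used \eqref{eq:eta}. Since $\Gamma$ is small, (3) follows.
\end{proof}

We can now prove the main result.

\begin{proof}[Proof of Theorem \ref{thm:main}]
That (2) implies (1) is \eqref{eq:suff}. The sequence $(\gamma_j)$ is bounded, so if (2) fails, then $\sum_j\gamma_j^a<\infty$ for some $a>1$. It remains to show that $x_0=0$ is then not $Q_a$-regular.

Let $\psi$ and $\lambda$ be as in Proposition \ref{prop:psi}. Let $f\in C_0^\infty(B(0,1))$ satisfy $0\le f\le\lambda$ and $f(0)=\lambda$. The function $(f-\psi)_+\in W^{1,p}(\R^n)$ is quasicontinuous and vanishes quasieverywhere outside $\Omega$. Hence it belongs to $W^{1,p}_0(\Omega)$, see \cite[Chapter 4]{HKM}. By Lemma \ref{lem:obstacle}, there is a $Q_a$-quasiminimizer $u\le\psi$ with $u-f\in W^{1,p}_0(\Omega)$. Almost every point of $B(0,1)\cap\{\psi<\lambda/2\}$ lies in $\Omega$. Therefore
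\[
\liminf_{\Omega\ni x\to0}u(x)\le\lambda/2<f(0).\qedhere
\]
\end{proof}

\section{Failure of the Wiener criterion and the Kellogg property}\label{sec:examples}

\begin{proof}[Proof of Corollary \ref{cor:main}]
(1) Define $\ell_k$, $k\ge0$, by
\[
\ell_k^{n-p}=2^{-nk}(k+k_0)^{2p}.
\]
We choose the integer $k_0\ge1$ so large that $2^{-n/(n-p)}\le\ell_{k+1}/\ell_k<1/2$ for all $k$. Start with a closed cube of side $\ell_0$, and replace each cube of generation $k$ by its $2^n$ corner cubes of side $\ell_{k+1}$. Let $E$ be the resulting Cantor set, and let $\Omega=B\setminus E$, where $B$ is an open ball containing $E$. Then $E\subset\partial\Omega$.

We first show that $\capp_p(E)>0$. Let $\varphi\in C_0^\infty(\R^n)$ with $\varphi\ge1$ on $E$. Let $m_k$ be the average of $\varphi$ over the union of the cubes $I$ of generation $k$. Then $\liminf_km_k\ge1$, and $|m_0|\le C\|\nabla\varphi\|_p$ by the Sobolev inequality. The Poincar\'e and H\"older inequalities give
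\[
|m_{k+1}-m_k|\le C2^{-nk}\ell_k^{1-\frac np}\sum_I\|\nabla\varphi\|_{L^p(I)}\le C2^{-\frac{nk}p}\ell_k^{1-\frac np}\|\nabla\varphi\|_p=\frac{C\|\nabla\varphi\|_p}{(k+k_0)^2}.
\]
Summing over $k$ gives $1\le C\|\nabla\varphi\|_p$. By the Kellogg property for $p$-harmonic functions \cite[Chapter 9]{HKM}, quasievery point of $E$ is $1$-regular.

Next, let $I$ be a cube of generation $k$, let $F=E\cap I$, and let $N=k+k_0$. For $i\ge k$, let $\varphi_i$ equal $1$ where $\dist(\cdot,F)\le\ell_{i+1}$, equal $0$ where $\dist(\cdot,F)\ge\ell_i$, and be affine in the distance in between. Since $F$ is covered by $2^{n(i-k)}$ cubes of side $\ell_i$, we have
\[
\|\nabla\varphi_i\|_p^p\le C2^{n(i-k)}\ell_i^{n-p}\le C\ell_k^{n-p},\qquad k\le i<k+N.
\]
These gradients are nonzero on essentially disjoint sets. Testing the capacity with $N^{-1}\sum_{i=k}^{k+N-1}\varphi_i$ gives
\[
\capp_p(F)\le CN^{1-p}\ell_k^{n-p}.
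\]
Let $x_0\in E$ and $\ell_{k+1}<2^{-j}\le\ell_k$. The ball $\overline B(x_0,2^{-j})$ meets a bounded number of cubes of generation $k$, and $k\approx j$ for large $j$. Hence $\gamma_j\le C/j$ for large $j$, so that $\sum_j\gamma_j^a<\infty$ for every $a>1$. Given $Q>1$, choose $a>1$ with $Q_a\le Q$. By Theorem \ref{thm:main}, $x_0$ is not $Q$-regular.

(2) Let $a=a(n,p,Q)$ be as in \eqref{eq:suff}, and let $e$ be a unit vector. Set
\[
\Omega=B(0,1)\setminus\Bigl(\{0\}\cup\bigcup_{i\ge1}\overline B\bigl(\tfrac342^{-i}e,\,2^{-i-3}i^{-1/(a\kappa)}\bigr)\Bigr).
\]
A ball of radius $r$ has capacity $cr^{n-p}$. By monotonicity and subadditivity of the capacity, $\gamma_j\approx j^{-1/a}$ at the origin for $j\ge1$. Thus the origin is $Q$-regular by \eqref{eq:suff}. It is not $Q_{2a}$-regular by Theorem \ref{thm:main}, and consequently $Q'=Q_{2a}>Q$.
\end{proof}

\end{document}
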